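\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\para}{\medskip\refstepcounter{subsection}\noindent\textbf{\thesubsection.} }
\DeclareMathOperator{\KU}{KU}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Xg}{\mathfrak X}\newcommand{\tg}{\mathfrak t}\newcommand{\cg}{\mathfrak c}
\newcommand{\pg}{\mathfrak p}
\newcommand{\Pc}{\mathcal P}\newcommand{\Oc}{\mathcal O}\newcommand{\Vc}{\mathcal V}
\newcommand{\Ec}{\mathcal E}\newcommand{\Nc}{\mathcal N}\newcommand{\Lc}{\mathcal L}
\newcommand{\wh}{\widehat}
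\newcommand{\nod}{\mathrm{nod}}

\title{On the K-theory of affine Springer fibres\\ and Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the topological K-theory of an affine Springer fibre of a complex semisimple group, taken modulo a lattice, is the equivariant K-theory of the corresponding fibre for the Langlands dual group. The isomorphism has integral coefficients. It holds in every type and for every topologically nilpotent regular semisimple element, ramified or not, with no purity assumption. Translations on one side become characters on the other, so the endoscopic decomposition becomes Segal's localization theorem. The proof shows that the Poincar\'e sheaf of two dual Hitchin fibrations is invertible in a Grothendieck group, even after an isogeny, and then removes the abelian part of one fibre.
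\end{abstract}

\tableofcontents

\section{Introduction}

\para Over a local field of equal characteristic, orbital integrals count points of affine Springer fibres. The fundamental lemma reflects a relation between the homology of these fibres for a group and for its endoscopic groups. Goresky, Kottwitz and MacPherson \cite{GKM} found this relation for unramified elements, assuming purity, and Chaudouard and Laumon \cite{CL1} extended it to truncated fibres. In both computations the homology is a module over the functions on the dual torus $\wh T$, and the endoscopic group attached to $\kappa\in\wh T$ appears when one localizes at $\kappa$. The fundamental lemma and its weighted form have since been proved by global methods \cite{N1,CL2,HD}, with coefficients of characteristic zero.

A module over the functions on $\wh T$ whose localization at $\kappa$ depends only on the centralizer of $\kappa$ in $\wh G$ behaves like the equivariant K-theory of a space attached to $\wh G$. We show that, once homology is replaced by K-theory, this is exactly what it is. The space is the affine Springer fibre of $\wh G$, and the identification holds over $\ZZ$.

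\para\label{p:statement} Let $F=\CC((\varepsilon))$. Let $G$ be a simply connected semisimple complex group, with maximal torus $T$ and Weyl group $W$, and let $(\wh G,\wh T)$ be its dual. An invariant form identifies $\cg=\tg/W$ with $\wh\tg/W$. Let $\gamma\in\mathfrak g(F)$ and $\wh\gamma\in\wh{\mathfrak g}(F)$ be topologically nilpotent regular semisimple elements with the same image in $\cg(F)$. We write $\Xg$ for the affine Springer fibre of $\gamma$ in the affine Grassmannian of $G$, and $\wh\Xg$ for that of $\wh\gamma$ in the neutral component of the affine Grassmannian of $\wh G$.

The centralizers $T_\gamma$ and $\wh T_\gamma$ are the twists of $T$ and $\wh T$ by the same element $w\in W$. We have $\pi_0(T_\gamma(F))=X_*(T)_w$ (cf.\ \cite{Ko}), and $\wh T^w$ is a subgroup of $\wh T_\gamma(F)$. Let $\wh T_\gamma(F)^1$ be the subgroup preserving the neutral component of the Grassmannian, and put
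$$\wh D=\wh T^w\cap \wh T_\gamma(F)^1 .$$
Let $N\geq 1$ be a multiple of the order of $w$. Choose lattices
$$\Lambda_N\subset T_\gamma(F),\qquad \wh\Lambda\subset \wh T_\gamma(F)^1$$
that map isomorphically onto $N\cdot X_*(T)_w$ and onto $\pi_0(\wh T_\gamma(F)^1)/\text{torsion}$ respectively. They act freely on $\Xg$ and $\wh\Xg$, with compact quotients \cite{KL}. We write $\wh D[N]$ for the $N$-torsion of $\wh D$.

\begin{theorem}\label{main}
For $i=0,1$ there is an isomorphism
$$\KU^i(\Lambda_N\backslash\Xg)\;\simeq\;\KU^i_{\wh D[N]}(\wh\Lambda\backslash\wh\Xg).$$
It transforms the action of $\lambda\in X_*(T)$ through $\pi_0(T_\gamma(F))$ into multiplication by the character $\lambda$ of $\wh D[N]\subset\wh T$.
\end{theorem}

If $T_\gamma$ is anisotropic, the lattices are trivial and $\wh D$ is finite. The theorem then reads
$$\KU^*(\Xg)\simeq \KU^*_{\wh D}(\wh\Xg).$$

Segal's localization theorem \cite{Se} and the Chern character give the following consequence at once. Recall that the support of a prime ideal $\pg$ of the representation ring of a finite abelian group is the common kernel of the characters $\chi$ with $1-\chi\in\pg$. It is a cyclic group.

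\begin{corollary}
Let $\pg$ be a prime ideal of $R(\wh D[N])$, of any residue characteristic, and let $\kappa$ generate its support. Then
$$\KU^*(\Lambda_N\backslash\Xg)_\pg\simeq \KU^*_{\wh D[N]}(\wh\Lambda\backslash\wh\Xg^\kappa)_\pg .$$
In particular, for every $\kappa\in\wh D[N]$ there is an isomorphism of $\ZZ/2$-graded spaces
$$H^*(\Lambda_N\backslash\Xg,\CC)_\kappa\simeq H^*(\wh\Lambda\backslash\wh\Xg^\kappa,\CC)^{\wh D[N]}.$$
\end{corollary}

The fixed locus $\wh\Xg^\kappa$ is a union of components of affine Springer fibres of the connected centralizer of $\kappa$ in $\wh G$, which is the dual of the endoscopic group. So the last isomorphism has the form of the fundamental lemma followed by the non-standard fundamental lemma. Theorem \ref{main} joins these relations, for all $\kappa$, into one statement that also accounts for torsion. No prime is excluded.

\para As an illustration, take $G=\mathrm{SL}(2)$ and $\gamma=\mathrm{diag}(\varepsilon,-\varepsilon)$, and put $R=\ZZ[x]/(x^N-1)$. Then $\Lambda_N\backslash\Xg$ is a cycle of $N$ projective lines, rotated by $x$. Its $\KU^0$ is $\ZZ\oplus R$ and its $\KU^1$ is $\ZZ$. On the other side, $\wh\Lambda\backslash\wh\Xg$ is a nodal cubic on which $\mu_N$ acts faithfully. Its equivariant $\KU^0$ is $R\oplus\ker(1-x)$ and its equivariant $\KU^1$ is $R/(1-x)$. The two answers agree as $R$-modules.

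\para The proof is global. We place the two fibres in dual Hitchin fibrations $M\to S\leftarrow \wh M$ and extend the Poincar\'e bundle of \cite{DP,CZ} to a reflexive sheaf on $M\times_S\wh M$. We control this sheaf precisely only where the cameral curve is nodal. Elsewhere the failure of the Fourier inversion formula has small support, and we prove that it is nilpotent in the Grothendieck group. The same holds after we divide $\wh M$ by a finite group of translations and replace $M$ by the dual covering (Theorem \ref{global}). For a suitable group, the two special fibres become the spaces of Theorem \ref{main} multiplied by tori, and we then remove the tori.

\para That endoscopy is mirror to orbifold points is an idea of Frenkel and Witten \cite{FW}, following Hausel and Thaddeus \cite{HT}. Groechenig, Wyss and Ziegler \cite{GWZ} proved it for point counts of anisotropic Hitchin fibres. In type $A$ one has derived equivalences for compactified Jacobians \cite{Ar,MRV}, from which Groechenig and Shen \cite{GS} obtained an integral comparison of the K-theories of Higgs moduli spaces; see also \cite{PT}. Those equivalences use the Hilbert scheme of the plane. For general groups, the Poincar\'e bundle with one regular variable is studied in \cite{AF,Li}, and local Fourier--Mukai transforms are studied in \cite{Loc}.

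Several steps below are borrowed. The support estimate of \S\ref{p:support} and the duality argument of \S\ref{p:nodalconv} are Arinkin's \cite{Ar}, after Mumford. Maulik, Shen and Yin \cite{MSY} used that estimate to control algebraic cycles with rational coefficients. Lemma \ref{strata} adapts the classical estimate for Severi varieties, and its non-strict form is Ng\^o's $\delta$-regularity. What is added here is the nilpotence criterion, its application to arbitrary groups and isogenies, and the passage to affine Springer fibres.

We work over $\CC$, so there is no statement about Frobenius. We do not treat truncated fibres, and we prove nothing about purity.

\para Sections \ref{s:not} and \ref{s:K} contain notation and the K-theoretic preliminaries. Section \ref{s:hitchin} establishes the geometry of the Hitchin fibration that we need. The Poincar\'e sheaf is constructed in Section \ref{s:poincare}, and its convolution with its dual is studied in Section \ref{s:conv}. The global theorem is proved in Section \ref{s:isog}, and Theorem \ref{main} in Section \ref{s:local}.

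\section{Notation}\label{s:not}

\para All varieties are complex. We write $r$ for the rank of $G$, $Z_G$ for its centre and $Q\subset X^*(T)$ for its root lattice, which is the coroot lattice of $\wh G$. The discriminant is the function $\mathfrak D=\prod_\alpha\alpha$ on $\cg$, the product being over all roots. Up to a constant it is the same for $G$ and $\wh G$. The regular centralizers are denoted by $J$ and $\wh J$.

\para The \emph{affine part} of a connected commutative algebraic group is its largest connected affine subgroup. We write $G_0$ for the Grothendieck group of coherent sheaves and $G_0^\Gamma$ for its equivariant version. If $M$ is smooth, and proper over $S$, then $G_0(M\times_SM)$ is a ring under convolution \cite[Ch.~5]{CG}.

\section{Equivariant K-theory}\label{s:K}

\para\label{p:realization} Let $M$ be a smooth quasi-projective variety, proper over a variety $S$, with an action of a finite abelian group $\Gamma$ over $S$. The rule $V\mapsto \KU_\Gamma(M_V)$ is a sheaf of spectra on $S(\CC)$, with stalk $\KU_\Gamma(M_a)$ at $a$. By \cite{Mo} and \cite[\S2]{GS}, this sheaf is the topological K-theory relative to $S$ of the category of perfect complexes on $[M/\Gamma]$.

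Consequently a class in $G_0$ of the fibre product of two such stacks defines a morphism between their sheaves. This construction is additive and is compatible with convolution and with smooth base change on $S$. The graph of an automorphism acts by that automorphism, and a line bundle on the diagonal acts by multiplication.

\para Keep $M$, $S$ and $\Gamma$, and let $\Gamma$ act diagonally on $M\times_SM$.

\begin{proposition}\label{nilp}
Let $Z\subset M\times_SM$ be closed and $\Gamma$-stable. Suppose that for every subgroup $C\subset\Gamma$ and all connected components $Y,Y'$ of $M^C$,
$$\dim\big(Z\cap(Y\times Y')\big)<\tfrac12(\dim Y+\dim Y').$$
Then every element $e$ of $R=G_0^\Gamma(M\times_SM)$ that comes from $G_0^\Gamma(Z)$ is nilpotent.
\end{proposition}

\begin{proof}
Filter the non-equivariant groups $G_0$ by the dimension of supports. Refined pull-back along a regular embedding of codimension $c$ lowers this filtration by $c$, by deformation to the normal cone and homotopy invariance of Chow groups. Hence, for smooth $Y,Y',Y''$, the convolution of classes of dimensions at most $i$ on $Y\times_SY'$ and at most $i'$ on $Y'\times_SY''$ has dimension at most $i+i'-\dim Y'$. Call $\frac12(\dim Y+\dim Y')-i$ the \emph{defect} of the first class. Defects add under convolution, and they do not decrease under multiplication by vector bundles. A sufficiently long product of classes of positive defect is therefore zero.

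Let $\pg$ be a prime of $R(\Gamma)$, with residue field $k(\pg)$ and support $C$. We show that $e$ is nilpotent in $R\otimes k(\pg)$. Embed $\Gamma$ in a torus $\Theta$ and put
$$M_1=\Theta\times^\Gamma M,\qquad S_1=(\Theta/\Gamma)\times S,\qquad Z_1=\Theta\times^\Gamma Z .$$
Then $R=G_0^\Theta(M_1\times_{S_1}M_1)$. The torus $\Theta/C$ is the complement of the coordinate hyperplanes in a representation of $\Theta$. The localization sequence thus gives
$$R\otimes_{R(\Gamma)}R(C)=G_0^C(M_1\times_{S_1}M_1).$$
The inequality of the statement holds for $Z_1$ and $M_1^C$, since every dimension increases by $\dim\Theta$.

For a non-trivial character $\chi$ of $C$, the element $1-\chi$ is invertible in $k(\pg)$. By the concentration theorem \cite{Th}, the image of $e$ is $i_*u$ for some $u\in G_0(Z_1^C)\otimes k(\pg)$, where $i$ is the inclusion of the fixed points. The class $u$ has positive defect. The excess intersection formula gives
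$$i_*u*i_*u'=i_*\big(u*(\lambda_{-1}\cdot u')\big),$$
where $\lambda_{-1}$ is the Koszul class of the conormal bundle of $M_1^C$ on the middle factor. So $e$ is nilpotent in $R\otimes k(\pg)$.

Suppose that $e$ is not nilpotent. As $R(\Gamma)$ is Noetherian, there is an ideal $I$ that is maximal among those for which $e$ is not nilpotent in $R/IR$. If $s,s'\notin I$, then powers of $e$ lie in $(I,s)R$ and in $(I,s')R$, so a power lies in $(I,ss')R$. Thus $ss'\notin I$, and $I$ is prime. By what precedes, $se^n\in IR$ for some $s\notin I$ and some $n$. We also have $e^m\in(I,s)R$ for some $m$. Hence $e^{m+n}\in IR$, a contradiction.
\end{proof}

\section{Hitchin fibrations}\label{s:hitchin}

\para Let $X$ be a smooth projective connected curve of genus $g\geq2$, with canonical bundle $K$. Let $L$ be the square of a line bundle, of degree $\ell\geq 4g$. The Hitchin bases of $G$ and $\wh G$ are both $H^0(X,\cg_L)$. Let $S$ be the open set of those $a$ for which $\mathfrak D(a)\neq0$ and the multiple zeros of $\mathfrak D(a)$ have total multiplicity less than $2\ell$. Let $S^\diamond\subset S$ be the open set where all zeros are simple.

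For $a\in S$, let $U_a\subset X$ be the complement of the zeros of $\mathfrak D(a)$, and let $\widetilde U_a\to U_a$ be the cameral $W$-covering. Let $\pi:Y_a\to X$ be its smooth compactification, and $f\in H^0(Y_a,\tg\otimes\pi^*L)$ the tautological section.

\begin{lemma}\label{roots}
Let $\alpha$ be a root. On each component of $Y_a$, the section $\alpha(f)$ vanishes at some point above a simple zero of $\mathfrak D(a)$. In particular $Y_a$ is connected and its inertia groups generate $W$.
\end{lemma}

\begin{proof}
On a component of degree $n$ over $X$, the section $\alpha(f)$ has $n\ell$ zeros, and its square divides $\pi^*\mathfrak D(a)$. If all these zeros lay above multiple zeros of $\mathfrak D(a)$, the latter would have total multiplicity at least $2\ell$. Above a simple zero, the inertia group at a zero of $\alpha(f)$ is generated by $s_\alpha$.
\end{proof}

\para\label{p:facts} We use the geometry of \cite[\S\S3, 4, 6.1]{N1}, whose proofs are valid over $\CC$. By Lemma \ref{roots}, every $a\in S$ is anisotropic.

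An automorphism of a Higgs bundle over $a$ is an element $s\in T^W$ \cite[\S4.11]{N1}. At a simple zero of the discriminant the Higgs field is regular, and this forces $\alpha(s)=1$ for the corresponding root. By Lemma \ref{roots}, $s$ is central. Since inertia generates $W$, the group of components of the Picard stack at $a$ is the fundamental group of the structure group \cite[\S4.10]{N1}. The same statements hold for $\wh G$.

Let $M$ be the Hitchin stack of $G$ over $S$, rigidified by $Z_G$. Let $\wh M$ be the neutral component of the Hitchin stack of $\wh G$ over $S$. Define $P$ and $\wh P$ in the same way from the Picard stacks. The Higgs bundles in question are stable, so $M$ and $\wh M$ are quasi-projective varieties (cf.\ \cite[Lemma 5.19]{FZ}). The following facts, and everything else in this section, hold for both of them.

\begin{enumerate}
\item The variety $M$ is smooth. The morphism $M\to S$ is projective and flat, with integral fibres of some dimension $d$. We have $\dim S=d+\nu$, where $\nu=r(\ell-2g+2)$.
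\item The group scheme $P\to S$ is smooth and commutative, with connected fibres. It acts on $M$, and the Kostant section identifies it with the regular locus of $M$. This locus is dense in every fibre and is the whole fibre over $S^\diamond$. Its complement thus has codimension at least $2$.
\item Put $\Vc=(\pi_*\Oc_{Y_a}\otimes\tg)^W$ and $d_a=h^1(X,\Vc)$. The abelian quotient of $P_a$ has dimension $d_a$. So does the image of the homomorphism $P_a\to\Hom(Q,\Pic Y_a)$ defined by $\pi^*J\to T$.
\end{enumerate}

By (2), the sheaf $\omega_{M/S}$ is pulled back from $S$. So the fibres have trivial dualizing sheaf.

\para We call $a$ \emph{nodal} if, at each multiple zero $y$ of $\mathfrak D(a)$, the multiplicity is $2$ and $a(y)$ is a smooth point of the hypersurface $\mathfrak D=0$. These zeros are the \emph{nodes} of $a$. The nodal points form an open set $S^\nod\supset S^\diamond$. Put $B=S-S^\nod$.

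\begin{lemma}\label{strata}
Let $\Sigma\subset S$ be irreducible and let $a$ be a general point of $\Sigma$. Then $\dim\Sigma\leq d_a+\nu$. The inequality is strict if $\Sigma\subset B$.
\end{lemma}

\begin{proof}
Near $a$ in $\Sigma$, the zeros of the discriminant form disjoint sections, and the curves $Y_s$ form a smooth family. We may also assume that the set of roots vanishing at each point above such a section is constant. Near one of these points, write $\zeta^e=z-y(s)$, where $z$ is a coordinate on $X$, and $f=\sum_{k\geq0}f_k(s)\zeta^k$.

Differentiate along a tangent vector to $\Sigma$, keeping $z$ fixed. The result $\dot f$ has a pole of order at most $e-1$. It is therefore a section of
$$(\pi_*\omega_{Y_a/X}\otimes\tg)^W\otimes L=\Vc^*\otimes L .$$
It determines the tangent vector, so $T_a\Sigma$ embeds in $H^0(\Vc^*\otimes L)$.

The tensor product of $\Vc$ with a line bundle of negative degree has no sections. By Serre duality, $H^1(\Vc^*\otimes L(-y))=0$ for all $y$, so $\Vc^*\otimes L$ is globally generated and has no $H^1$. As $H^0(\Vc)=\tg^W=0$, Riemann--Roch gives $h^0(\Vc^*\otimes L)=d_a+\nu$. This proves the inequality.

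Suppose that the nodal condition fails at $y$. Let $\tg'$ be the span of the coroots of the roots that vanish at our point above $y$, and let $f'$ be the component of $f$ in $\tg'$. Then $f'$ vanishes at $\zeta=0$ for all $s$, so
$$\dot f'\equiv-\dot y\,\partial_zf'\pmod{\Vc^*\otimes L(-y)} .$$
Thus the $\tg'$-component of the value of $\dot f$ at $y$ lies in a fixed subspace of dimension at most $1$. If $\dim\tg'\geq2$, this is a non-trivial condition. If $\dim\tg'=1$, the discriminant has order at least $3$, so $f'$ has order at least $3/2$ in $z-y$. That component is then zero, which is again a non-trivial condition. Global generation gives the strict inequality.
\end{proof}

\para Let $\Gamma$ be a finite group of sections of $P$, over $S$ or over a variety \'etale over $S$. It acts on $M$ by translations.

\begin{lemma}\label{fixed}
Let $Y$ be a connected component of $M^\Gamma$. Then $Y_a$ is stable under $P_a$, and $\dim Y_a\leq\frac12(\dim Y-\nu)$.
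\end{lemma}

\begin{proof}
The first assertion holds because $P_a$ is connected and commutes with $\Gamma$.

Choose a reduced divisor $\mathfrak d\in|L\otimes K^{-1}|$ contained in $U_a$. Near $M_a$, evaluation of the characteristic along $\mathfrak d$ is a smooth morphism from $M$ to a variety of dimension $\nu$. Its fibres carry symplectic forms $\omega$, and the Hitchin fibres in them are Lagrangian. The Hamiltonian fields of functions on $S$ are given by the action of $\Lie P$. For these facts see \cite{Bo,Ma,N2}.

An element $\sigma\in\Gamma$ preserves these functions and fields. On the regular locus, the closed form $\eta=\sigma^*\omega-\omega$ is therefore killed by all vertical vectors, and so comes from the base. Then $(\sigma^n)^*\omega-\omega=n\eta$, which gives $\eta=0$.

It follows that $Y$ meets each symplectic fibre in a symplectic submanifold of dimension $\dim Y-\nu$. In it $Y_a$ is isotropic, being a subvariety of an isotropic variety \cite[\S1.3]{CG}.
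\end{proof}

\para\label{p:nodal} Let $a$ be nodal, with $\delta$ nodes. For points of $S$ near $a$, the discriminant near the $i$-th node is a unit times $(z-z_i)^2+t_i$, where $z_i$ and $t_i$ are functions on $S$. These functions are the same for $G$ and $\wh G$.

\begin{lemma}\label{normalform}
The functions $t_1,\dots,t_\delta$ are part of a coordinate system at $a$. Let $m\in M_a$, and let $I$ be the set of nodes where its Higgs field is not regular. Near $m$, the variety $M$ is analytically the product of a polydisc and of the space over $S$ with equations
$$x_iy_i=t_i\qquad(i\in I).$$
\end{lemma}

\begin{proof}
Near a node, the Higgs field and its deformations reduce to a Levi subalgebra of semisimple rank one. If $i\in I$, the $\mathfrak{sl}_2$-component of the field is conjugate to a unit times $z\,\mathrm{diag}(1,-1)$. The cokernel of its adjoint action on $\mathfrak{sl}_2[[z]]$ is the sum of the diagonal matrices and of the two constant root spaces. So its deformations are conjugate to units times
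$$\begin{pmatrix}z-z_i&x_i\\ y_i&-z+z_i\end{pmatrix},$$
and $x_iy_i=t_i$ is the miniversal deformation relative to the characteristic.

Away from $I$ the field is regular, so it lifts locally along any deformation of $a$. There is no obstruction to gluing local lifts on a curve. This gives the local form. Applying it to a point $m$ that is non-regular at every node, and using the smoothness of $M$, we see that the $dt_i$ are independent.
\end{proof}

The local Picard group at a node has neutral component $\Gm$. So $P_a$ is semi-abelian, with a torus of dimension $\delta$.

Suppose that $\delta=1$. The torus $\Gm$ fixes the non-regular points of $M_a$, whose Higgs fields are diagonal near the node. These points form a single $P_a$-orbit. Indeed, any two of them are locally isomorphic on $X$, so they differ by a torsor under their commutative sheaf of automorphisms. The morphism from $J$ to this sheaf is generically an isomorphism, hence surjective on $H^1$.

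\section{The Poincar\'e sheaf}\label{s:poincare}

\para Let $\widetilde U\to S$ be the family of the curves $\widetilde U_a$. Over $\widetilde U$ the regular centralizers become $T$ and $\wh T$. The isomorphisms between a Higgs bundle and the Kostant section form a $T$-torsor there. For $\mu\in Q$ we obtain a line bundle $\Ec_\mu$ on $M\times_S\widetilde U$. Viewing $\mu$ as a cocharacter of $\wh T$, we also obtain a morphism $q_\mu:\widetilde U\to\wh P$, which modifies the trivial torsor by $\mu$ at the given point.

We use the duality theorem of Donagi--Pantev \cite{DP} and Chen--Zhu \cite[\S3]{CZ}, the latter for an arbitrary positive $L$. Restricted to abelian parts, it says:

\emph{Over $S^\diamond$, the abelian schemes $P$ and $\wh P$ are dual, and the pull-back of the Poincar\'e bundle $\Pc$ by $1\times q_\mu$ is $\Ec_\mu$.}

\noindent The second assertion is the definition of the duality in \cite{CZ}.

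The variety $P\times_S\wh P$ is smooth, with irreducible fibres over $S$. So $\Pc$ extends uniquely to a line bundle on it that is trivialized along the zero section. The two partial group laws of $\Pc$ extend as well: their divisors come from $S$ and do not meet the zero section.

The variety $M\times_S\wh M$ is a local complete intersection, and the complement of $P\times_S\wh P$ in it has codimension at least $2$. It is therefore normal. We write $\Pc$ again for the reflexive extension, and $\Pc^\vee$ for its dual sheaf. These are line bundles on the smooth open sets $P\times_S\wh M$ and $M\times_S\wh P$. By reflexivity, we have isomorphisms in families
\begin{equation}\label{mult}
\Pc(pm,\wh m)\simeq\Pc(p,\wh m)\otimes\Pc(m,\wh m),\qquad
\Pc(m,q\wh m)\simeq\Pc(m,q)\otimes\Pc(m,\wh m)
\end{equation}
for $p\in P$ and $q\in\wh P$. They satisfy the identities of a biextension, because they do so over $S^\diamond$. The same argument on divisors gives
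\begin{equation}\label{AJ}
(1\times q_\mu)^*\Pc\simeq\Ec_\mu\quad\text{on }M\times_S\widetilde U .
\end{equation}
For $p\in P_a$ and $q\in\wh P_a$, we write $\Pc_p$ and $\Pc_q$ for the resulting line bundles on $\wh M_a$ and on $M_a$.

\para The next two lemmas also hold with the roles of the two groups exchanged.

\begin{lemma}\label{inj}
If $p\in P_a$ is a non-zero torsion point, then $\Pc_p$ is non-trivial on $\wh M_a$.
\end{lemma}

\begin{proof}
Multiplication by the order $n$ of $p$ is \'etale, so $p$ extends locally to a nowhere zero $n$-torsion section. By \eqref{mult}, this section defines a $\mu_n$-torsor on a neighbourhood of $\wh M_a$. If $\Pc_p$ is trivial, so is the torsor on $\wh M_a$, which is integral and projective. By proper base change the torsor is trivial on the nearby smooth fibres. This contradicts the duality over $S^\diamond$.
\end{proof}

\begin{lemma}\label{countable}
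Let $\Nc$ be a line bundle on $\wh P_a$. The set of $p\in P_a$ such that $\Pc_p\otimes\Nc$ is torsion in $\Pic(\wh P_a)$ is contained in countably many cosets of the affine part of $P_a$.
\end{lemma}

\begin{proof}
Let $A$ and $\wh A$ be the abelian quotients of $P_a$ and $\wh P_a$. The Picard group of a connected commutative group is the quotient of that of its abelian quotient by a finitely generated subgroup. In particular the restriction of $\Pc$ to $P_a\times\wh P_a$ comes from a line bundle on $A\times\wh A$. This line bundle defines a homomorphism $u:A\to\Pic^0(\wh A)$. The lemma and its symmetric form both follow if $u$ is an isogeny.

If $p$ lies above $\ker u$, then $\Pc_p$ is trivial on $\wh P_a$. By \eqref{AJ}, the line bundles on $Y_a$ attached to $p$ are trivial on $\widetilde U_a$, so they lie in a countable subgroup of $\Pic Y_a$. By \S\ref{p:facts}(3), $\ker u$ is finite. Since $\dim A=\dim\wh A$, the map $u$ is an isogeny.
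\end{proof}

\para We now determine the singularities of $\Pc$ over the nodal locus.

\begin{proposition}\label{CM}
Over $S^\nod$, the sheaves $\Pc$ and $\Pc^\vee$ are maximal Cohen--Macaulay.
\end{proposition}

\begin{proof}
By Lemma \ref{normalform}, the fibre product is locally a product of a polydisc and of cones $x_iy_i=u_iv_i$. Its local class group is freely generated by the divisors $x_i=u_i=0$. Let $k_i$ be the coordinates of the class of $\Pc$. On one cone, the modules of class $\pm1$ are the ideals $(x,u)$ and $(x,v)$, which are Cohen--Macaulay. External products of such modules are Cohen--Macaulay. It is therefore enough to prove that $k_i=\pm1$.

The integer $k_i$ can be read at a general point of the locus $x_i=y_i=u_i=v_i=0$. So we may suppose that $a$ has one node, and we drop the index. Fix a non-regular point $m\in M_a$. By \eqref{mult} and \S\ref{p:nodal}, $|k|$ is the same at $(m,\wh m)$ for all non-regular $\wh m\in\wh M_a$.

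Suppose that an integer $n\geq2$ divides $k$. Let $\zeta$ be a point of order $n$ of the torus $\Gm\subset P_a$, extended locally to a torsion section. It fixes $m$ and preserves the branch $x=0$. Thus $\zeta^*x=\epsilon x$ for a unit $\epsilon$ with $\epsilon(m)^n=1$. By \eqref{mult} there is an isomorphism
$$\theta:\zeta^*\Pc\to\Pc_\zeta\otimes\Pc .$$
As $\zeta m=m$, its restriction to $\{m\}\times\wh P_a$ is a trivialization $s$ of $\Pc_\zeta$ on $\wh P_a$.

Near a point $(m,\wh m)$ with $\wh m$ non-regular, identify $\Pc$ with the sheaf of functions of order at least $k$ along $x=u=0$. Pull-back of functions gives an isomorphism $\theta_0:\zeta^*\Pc\to\Pc$. Since $\mathcal{E}nd(\Pc)=\Oc$, the ratio $\theta\theta_0^{-1}$ trivializes $\Pc_\zeta$ near $(m,\wh m)$.

Along $\{m\}\times\wh P_a$, the sheaf $\Pc$ is generated by $1$ where $u\neq0$ and by $x^k$ where $v\neq0$. As $\epsilon(m)^k=1$, the map $\theta_0$ is the identity on these fibres. So $s$ agrees there with $\theta\theta_0^{-1}$, and extends to a trivialization across $\wh m$. Hence $\Pc_\zeta$ is trivial on $\wh M_a$, contrary to Lemma \ref{inj}.
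\end{proof}

\section{Convolution}\label{s:conv}

\para\label{p:support} On $M\times_S\wh M\times_SM$, put
$$\mathcal F=p_{12}^*\Pc^\vee\otimes^{\mathbf L}p_{32}^*\Pc,\qquad \Psi=Rp_{13*}\mathcal F .$$
By flatness over $S$, the tensor product can be computed on the smooth variety $M\times\wh M\times M$, so it is bounded. Let $Z\subset M\times_SM$ be the support of $\Psi$. Exchanging the two groups, we obtain $\wh\Psi$ and $\wh Z$, for which the results of this section hold as well.

\begin{lemma}\label{support}
If $Y,Y'\subset M_a$ are closed and stable under $P_a$, then
$$\dim\big(Z\cap(Y\times Y')\big)\leq\dim Y+\dim Y'-d_a .$$
\end{lemma}

\begin{proof}
Let $(m,m')\in Z$. The derived fibre of $\Psi$ at this point has a non-zero cohomology group $H$, of finite dimension. It is a hypercohomology group of the derived restriction of $\mathcal F$ to $\wh M_a$. Let $\Nc$ be the line bundle $\Pc(m,\cdot)^{-1}\otimes\Pc(m',\cdot)$ on $\wh P_a$. Letting $\wh P_a$ act on $\wh M_a$ and using \eqref{mult}, we get $\Nc\otimes H\simeq\Oc\otimes H$. Taking determinants shows that $\Nc$ is torsion.

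Now let $m,m'$ be arbitrary. By \eqref{mult} and Lemma \ref{countable}, the closed set $\{p\in P_a:(m,pm')\in Z\}$ has dimension at most $d-d_a$. The morphism
$$P_a\times Y\times Y'\to Y\times Y',\qquad (p,m,m')\mapsto(m,pm'),$$
is smooth and surjective, of relative dimension $d$. The inverse image of $Z$ has dimension at most $\dim Y+\dim Y'+d-d_a$, and the lemma follows.
\end{proof}

\para\label{p:nodalconv} Put $n=\dim M=2d+\nu$. By Lemmas \ref{strata} and \ref{support}, we have $\dim Z\leq n$. The non-regular locus of $M_a$ is $P_a$-stable and has dimension less than $d$, so the same lemmas give
\begin{equation}\label{boundary}
\dim\big(Z-P\times_SP\big)<n .
\end{equation}

\begin{proposition}\label{nodalconv}
Over $S^\nod$, the complex $\Psi[d]$ is a line bundle on the diagonal.
\end{proposition}

\begin{proof}
We work over $S^\nod$. By Proposition \ref{CM}, the sheaves $\Pc$ and $\Pc^\vee$ are flat over the smooth variety $\wh M$, with Cohen--Macaulay fibres. So $\mathcal F$ is a Cohen--Macaulay sheaf of dimension $n+2d$. Let $\mathbb D$ denote Grothendieck duality. The fibres of $p_{13}$ have dimension $d$, whence
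$$\Psi[d]\in D^{\leq0},\qquad \mathbb D(\Psi[d])\in D^{\leq-n}.$$
Since $\dim Z\leq n$, the first inclusion implies $\mathbb D(\Psi[d])\in D^{\geq-n}$, and the second implies $\Psi[d]\in D^{\geq0}$. So $\Psi[d]$ is a Cohen--Macaulay sheaf of pure dimension $n$.

Let $(p,p')\in Z\cap(P_a\times P_a)$. Then $H^d(\wh M_a,\Pc_{p'-p})\neq0$. By Serre duality, $\Pc_{p-p'}$ has a non-zero section. This line bundle is algebraically trivial on an integral projective variety, so it is trivial. The points of $P_a$ with this property form a closed subgroup, which has no torsion by Lemma \ref{inj}. As $P_a$ is semi-abelian, the subgroup is zero, and $p=p'$.

By \eqref{boundary} and purity of dimension, $Z$ is the diagonal. Over $S^\diamond$, the sheaf $\Psi[d]$ is a line bundle on the diagonal \cite{Mu}. Having no embedded points, it is killed by the ideal of the diagonal everywhere. A maximal Cohen--Macaulay sheaf on a smooth variety is locally free, and the proposition follows.
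\end{proof}

\section{Isogenies}\label{s:isog}

\para Fix $a\in S$ and a finite subgroup $\Gamma\subset\wh P_a$. Replace $S$ by a connected affine \'etale neighbourhood of $a$ over which $\Gamma$ extends to a group of disjoint sections. Put $\Gamma^*=\Hom(\Gamma,\CC^\times)$.

By \eqref{mult}, the line bundles $\Pc_q$ for $q\in\Gamma$ define a $\Gamma^*$-torsor $M'\to M$. Its restriction $P'$ to $P$ is a commutative group scheme, which contains $\Gamma^*$ and acts on $M'$. Put
$$\wh M'=[\wh M/\Gamma].$$
The bundles $\Pc_q$ are trivialized on $M'$. So the pull-back of $\Pc$ to $M'\times_S\wh M$ is $\Gamma$-equivariant, and descends to a sheaf $\Pc'$ on $M'\times_S\wh M'$. The first isomorphism of \eqref{mult} holds for $\Pc'$ and $P'$. Over $S^\diamond$, the sheaf $\Pc'$ is the Poincar\'e bundle of the dual abelian schemes $P'$ and $\wh P/\Gamma$.

\begin{theorem}\label{global}
The class of $\Pc'$ in $G_0(M'\times_S\wh M')$ is invertible for convolution. In particular it induces an isomorphism
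$$\Phi:\KU^*(M'_a)\xrightarrow{\ \sim\ }\KU^*_\Gamma(\wh M_a).$$
\end{theorem}

\begin{proof}
It suffices to show that the two convolutions of $\Pc'$ with its dual are invertible. The last assertion then follows from \S\ref{p:realization}.

The convolution $\Psi'$ on $M'\times_SM'$ is the $\Gamma$-invariant part of the pull-back of $\Psi$, hence a direct summand of it. By Proposition \ref{nodalconv}, over $S^\nod$ the complex $\Psi'[d]$ is a line bundle on a union of components of $M'\times_MM'$. By \cite{Mu}, applied over $S^\diamond$, this union is the diagonal $\Delta$. Extend the line bundle to a line bundle $\Nc$ on $M'$. The localization sequence gives
$$(-1)^d[\Psi']=[\Delta_*\Nc]*(1+e),$$
where $e$ comes from the inverse image of $Z|_B$. By Lemma \ref{support} and the strict inequality of Lemma \ref{strata}, this set has dimension less than $\dim M'$. Proposition \ref{nilp}, for the trivial group, shows that $e$ is nilpotent.

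The complex $\wh\Psi$ is equivariant for the diagonal action of $\Gamma$. The direct image of $\Oc_{M'}$ on $M$ is $\bigoplus_{q\in\Gamma}\Pc_q$. By \eqref{mult}, the second convolution is therefore the direct image of $\wh\Psi$ under
$$[(\wh M\times_S\wh M)/\Gamma]\to\wh M'\times_S\wh M' .$$
This direct image is a homomorphism of convolution rings. So it is enough to prove that $[\wh\Psi]$ is invertible in $G_0^\Gamma(\wh M\times_S\wh M)$. As before,
$$(-1)^d[\wh\Psi]=[\Delta_*\wh\Nc]*(1+\wh e),$$
with $\wh\Nc$ an equivariant line bundle and $\wh e$ coming from $\wh Z|_B$.

Let $C\subset\Gamma$, and let $Y,Y'$ be components of $\wh M^C$. Stratify $B$ by irreducible sets $\Sigma$ on which $b\mapsto d_b$ is constant. By Lemmas \ref{fixed} and \ref{support}, the part of $\wh Z\cap(Y\times Y')$ over $\Sigma$ has dimension at most
$$\dim\Sigma+\tfrac12(\dim Y-\nu)+\tfrac12(\dim Y'-\nu)-d_b .$$
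By Lemma \ref{strata}, this is less than $\frac12(\dim Y+\dim Y')$. Proposition \ref{nilp} shows that $\wh e$ is nilpotent.
\end{proof}

\para\label{p:operators} By \eqref{mult}, the transform exchanges translation by a point of $P'$ with multiplication by the corresponding line bundle on $\wh M'$. We record two consequences.

First, $\Phi$ transforms the deck transformation $\chi\in\Gamma^*$ into multiplication by the character $\chi^{\pm1}$. The sign is fixed, and is reversed if one uses the dual kernel.

Second, let $v$ be a loop in $P'_a$ based at the origin, and let $\theta$ generate $\KU^1(S^1)$. Pull-back by the action $S^1\times M'_a\to M'_a$ sends $\xi$ to $\xi+\theta\,\partial_v\xi$, which defines an odd operator $\partial_v$. The line bundle $\Pc'$ on $S^1\times\wh M'_a$ has class $1+\theta e_v$, where $e_v\in\KU^1$ is the class of its clutching function $\wh M'_a\to U(1)$. Apply \S\ref{p:realization} over the base $P'$ and restrict to the loop. We obtain
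\begin{equation}\label{clifford}
\Phi\circ\partial_v=\pm\,e_v\cdot\Phi .
\end{equation}

\section{Affine Springer fibres}\label{s:local}

This section is devoted to the proof of Theorem \ref{main}.

\para Fix $y\in X$, with uniformizer $\varepsilon$. For $\ell$ large, Bertini's theorem provides $a\in S$ that agrees with the characteristic of $\gamma$ to any prescribed order at $y$, and whose discriminant has only simple zeros elsewhere. By local constancy \cite[\S3.5]{N1}, we may suppose that $\gamma$ and $\wh\gamma$ are given by the Kostant sections at $a$.

Put $P_y=T_\gamma(F)/J(\Oc_y)$ and $\wh P_y=\wh T_\gamma(F)^1/\wh J(\Oc_y)$, regarded as Lie groups. Since $\gamma$ is topologically nilpotent, $J(\Oc_y)$ is the product of $Z_G$ and a pro-unipotent group, and $\wh J(\Oc_y)$ is pro-unipotent. Thus
$$\pi_0(P_y)=X_*(T)_w/Z_G,\qquad \wh P_y=\wh D\times\wh\Lambda\times(\text{a vector group}).$$
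The product formula \cite[\S4.15]{N1} gives homomorphisms $\iota:P_y\to P_a$ and $\wh\iota:\wh P_y\to\wh P_a$, and homeomorphisms
\begin{equation}\label{product}
M_a\simeq(\Xg\times P_a)/P_y,\qquad \wh M_a\simeq(\wh\Xg\times\wh P_a)/\wh P_y,
\end{equation}
where the actions are free and proper.

The map $\iota$ is injective on torsion. Indeed, a torsion element of its kernel comes from a section of finite order of $J$ on $X-y$, and such a section is central by Lemma \ref{roots}. The same holds for $\wh\iota$. The images of the neutral components are the affine parts of $P_a$ and $\wh P_a$. So, with $s=\dim\tg^w$, the groups $\pi_1(P_a)$ and $\pi_1(\wh P_a)$ are free of rank $2d_a+s$.

We apply Section \ref{s:isog} with $\Gamma=\wh P_a[N]$.

\para Put $V=\Lie P_a$ and
$$E=\{(g,v)\in P_y\times V:\ \iota(g)=\exp v\},\qquad H=\pi_0(E).$$
Then $M_a=(\Xg\times V)/E$. The commutative Lie group $E$ has no torsion. Hence $E^0$ is a vector group and $H$ is free. The exact sequence
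$$0\to\pi_1(P_y)\to\pi_1(P_a)\to H\to\pi_0(P_y)\to0$$
shows that $H$ has rank $2d_a+s$. The space $(\Xg\times V)/E^0$ is a covering of $M_a$ with group $H$. It has the homotopy type of $\Xg$, which is connected \cite[\S4]{KL}.

For loops $\sigma$ in $M_a$ and $\tau$ in $\wh P_a$, let $\langle\sigma,\tau\rangle$ be the degree of $\Pc$ on $\sigma\times\tau$. Regard $\tau$ as an element of $\Lie\wh P_a$. By multiplicativity, for $q=\exp(\tau/k)$ the $\mu_k$-torsor attached to $\Pc_q$ has monodromy $\exp(\pm2\pi i\langle\sigma,\tau\rangle/k)$ along $\sigma$.

\begin{lemma}\label{perfect}
This defines a perfect pairing $H\times\pi_1(\wh P_a)\to\ZZ$. The covering $M'_a\to M_a$ is the one with group $H/NH\simeq\Gamma^*$.
\end{lemma}

\begin{proof}
By weak approximation, every $\wh J$-torsor is obtained by modifications at points of $U_a$. Since $Q$ has finite index in $X_*(\wh T)$ and $\wh P_a$ is divisible, the points $q_\mu(\widetilde u)$ generate $\wh P_a$. The Higgs bundles parametrized by $\Xg$ all coincide on $U_a$. By \eqref{AJ}, every $\Pc_q$ is therefore trivial on $\Xg$. As $\Xg$ is a connected union of projective varieties, the torsors attached to torsion points $q$ are trivial on it too. So the pairing factors through $H$.

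By Lemma \ref{inj}, the induced map $H\to\Hom(\wh P_a[k],\mu_k)$ is surjective for every $k$. The two lattices have the same rank, so the pairing is perfect.
\end{proof}

\para We next compute the pairing on local classes.

\begin{lemma}\label{reciprocity}
Let $h\in H$, and let $\lambda\in X_*(T)$ represent its image in $\pi_0(P_y)$. Let $t\in\wh D$ be of finite order. The monodromy along $h$ of the torsor attached to $\Pc_{\wh\iota(t)}$ is $\lambda(t)^{\pm1}$, with a fixed sign.
\end{lemma}

\begin{proof}
Write $U=U_a$. Let $\Lc$ be the local system of cocharacters of $J$ on $U$; that of $\wh J$ is $\Lc^*$. Let $\partial$ be a small circle around $y$.

Represent $h$ by a loop of $G$-Higgs bundles. Comparison with the Kostant section gives a $J$-torsor on $U\times S^1$, whose Chern class has a component $c\in H^1(U,\Lc)$. By \eqref{product}, this torsor is obtained on $\partial\times S^1$ by clutching with an element of $T_\gamma(F)$ that lifts the class of $h$. We may change the loop by an element of $Z_G$, and so arrange that
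$$c|_\partial=\pm\lambda\quad\text{in }H^1(\partial,\Lc)=X_*(T)_w .$$

Let $\wh P^\sharp$ be the group of $\wh J$-torsors trivialized on the formal discs at the points of $X-U$. Since $\wh G$ is adjoint, $\wh J$ has connected fibres. So the point of $\wh P^\sharp$ defined by $t$ lies in the neutral component. The exponential sequence identifies $\pi_1(\wh P^\sharp)$ with $H^1_c(U,\Lc^*)$, and the torsion of $\wh P^\sharp$ with $H^1_c(U,\Lc^*\otimes\QQ/\ZZ)$. The point defined by $t\in H^0(\partial,\Lc^*\otimes\QQ/\ZZ)$ is its coboundary $\delta t$.

Let $z$ be a loop in $\widetilde U_a$ and $\mu\in Q$. The loop $q_\mu(z)$ lifts to $\wh P^\sharp$, where it is Poincar\'e dual to the cycle $z\otimes\mu$. This is the classical statement for the generalized Jacobian of $\widetilde U_a$, followed by the norm. By \eqref{AJ}, the number $\langle h,q_\mu(z)\rangle$ is, up to a fixed sign, the value of $c$ on $z\otimes\mu$. These cycles span $H_1(U,\Lc^*\otimes\QQ)$, so pairing with $h$ is cup product with $\pm c$. The monodromy is thus given by
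$$c\cup\delta t=\pm\,c|_\partial\cup t,$$
which is the value of $\pm\lambda$ on $t$.
\end{proof}

\para We now split off a torus on each side. Put
$$A=\Lambda_N\backslash\Xg,\qquad \wh A=[(\wh\Lambda\backslash\wh\Xg)/\wh D[N]].$$
The order of $w$, and hence $N$, kills the torsion of $\pi_0(P_y)$ and the group $\pi_0(\wh D)$.

By Lemma \ref{perfect}, we have $M'_a=(\Xg\times V)/E_N$, where $E_N\subset E$ is the inverse image of $NH$. The image of $NH$ in $\pi_0(P_y)$ is that of $\Lambda_N$, and $E^0$ maps onto $P_y^0$. So we can write
$$E_N=E^0\times\Lambda_N\times H_1 .$$
Here the factor $\Lambda_N$ lifts the given lattice, and $H_1\subset\{1\}\times V$ is free of rank $2d_a$. Omitting the quotient by the vector group $E^0$ does not change the homotopy type. The space $(\Xg\times V)/(\Lambda_N\times H_1)$ is a principal $V/H_1$-bundle over $A$. It is trivial, because the homomorphism $\Lambda_N\to V$ can be deformed to zero. Thus
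\begin{equation}\label{split1}
M'_a\sim A\times V/H_1,
\end{equation}
compatibly with translations by $V$.

On the dual side, put $\wh V=\Lie\wh P_a$ and
$$\wh E=\{(g,v)\in\wh P_y\times\wh V:\ \wh\iota(g)\exp(-v)\in\Gamma\}.$$
Then $\wh M'_a=[(\wh\Xg\times\wh V)/\wh E]$. The torsion subgroup of $\wh E$ is $\wh D[N]$, so $\wh E^0$ is a vector group. As $\wh D=\wh D^0\cdot\wh D[N]$, we can write
$$\wh E=\wh E^0\times\wh D[N]\times\wh\Lambda\times H_2,$$
with $H_2$ contained in $\ker(\wh E\to\wh P_y)=N^{-1}\pi_1(\wh P_a)$. In this kernel, $H_2$ is a complement to the saturation of $X_*(\wh D^0)$. The preceding argument gives
\begin{equation}\label{split2}
\wh M'_a\sim\wh A\times\wh V/H_2 .
\end{equation}
This equivalence preserves stabilizers, so it preserves equivariant K-theory.

By Lemma \ref{perfect}, the lattices $NH$ and $N^{-1}\pi_1(\wh P_a)$ are dual. By Lemma \ref{reciprocity}, applied to the torsion points of $\wh D^0$, the subgroup $H_1\subset NH$ is the annihilator of $X_*(\wh D^0)$. Hence \emph{the pairing between $H_1$ and $H_2$ is perfect}.

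\para We can now finish the proof. Let $v_1,\dots,v_{2d_a}$ be a basis of $H_1$. These are loops in $P'_a$, and they act on \eqref{split1} by translations of the second factor. By the K\"unneth formula, the image of $\partial_{v_1}\cdots\partial_{v_{2d_a}}$ is
$$\KU^*(A)\otimes1\subset\KU^*(M'_a).$$

The restrictions of the classes $e_{v_i}$ to $\wh V/H_2$ form a basis of its $H^1$, by the perfectness just proved. By \eqref{split2} and the Leray--Hirsch theorem, $\KU^*(\wh M'_a)$ is a free $\KU^*(\wh A)$-module with basis the products of distinct $e_{v_i}$. The image of multiplication by $e=e_{v_1}\cdots e_{v_{2d_a}}$ is therefore $\KU^*(\wh A)\cdot e$, and $e$ is even.

By Theorem \ref{global} and \eqref{clifford}, the map $\Phi$ carries the first image isomorphically onto the second. We obtain isomorphisms
$$\KU^i(A)\simeq\KU^i(\wh A)\qquad(i=0,1).$$

It remains to compare the two actions. Let $\lambda\in X_*(T)$, choose $h\in H$ with the same image in $\pi_0(P_y)$, and let $\chi\in\Gamma^*$ be the class of $h$. The deck transformation $\chi$ acts on $\KU^*(A)\otimes1$ as $\lambda$ does.

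On $\wh M'_a$, the line bundle of $\chi$ comes from the character $(g,v)\mapsto\chi(\wh\iota(g)\exp(-v))$ of $\wh E$. Its restrictions to the free groups $\wh\Lambda$ and $H_2$ can be deformed to the trivial character. Its restriction to $\wh D[N]$ is $\lambda^{\pm1}$, by Lemma \ref{reciprocity}. By \S\ref{p:operators}, and after replacing $\Pc'$ by its dual if necessary, our isomorphism transforms the action of $\lambda$ into multiplication by the character $\lambda$. This proves Theorem \ref{main}.\hfill$\square$

\end{document}
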